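\documentclass[11pt,oneside]{amsart}
\usepackage[breaklinks,colorlinks]{hyperref}
\usepackage{enumerate,geometry,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\U}{\mathcal{U}}

\title[Minimal hypersurfaces with one negative principal curvature]{Minimal hypersurfaces in spheres with one negative principal curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed minimal hypersurface of $\mathbb{S}^{n+1}$, $n\ge4$, with at most one negative principal curvature at each point is a rotation hypersurface. If it is embedded, it is an equator or the Clifford hypersurface $S^1\times S^{n-1}$. In $\mathbb{S}^4$ the same holds whenever the Gauss--Kronecker curvature has a fixed sign and does not vanish identically. This gives a form of the Lawson conjecture that is valid in every dimension. The result extends to constant mean curvature, where it gives the corresponding form of the Pinkall--Sterling conjecture and a Hopf-type theorem in Euclidean and hyperbolic space. No symmetry, no condition on multiplicities and no bound on the curvature is assumed.
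\end{abstract}
\maketitle

\section{Introduction}

In the three-sphere, the simplest minimal surfaces are recognized by their topology. A minimal two-sphere is an equator, and Brendle \cite{B} proved Lawson's conjecture that an embedded minimal torus is the Clifford torus. Andrews and Li \cite{AL} then proved the conjecture of Pinkall and Sterling that embedded tori of constant mean curvature are surfaces of rotation.

In higher dimensions topology does not play this role. There are non-equatorial embedded minimal hyperspheres in every $\mathbb{S}^{n+1}$ with $n\ge3$ (see \cite{Hs1,QWZ}), and infinitely many embedded minimal copies of $S^1\times S^2$ in $\mathbb{S}^4$ \cite{Hs2}. Lai and Wei \cite{LW}, and Firester and Tsiamis \cite{FT}, have shown that every isoparametric hypersurface $M$ generates an embedded minimal $S^1\times M$, extending the hypertorus of Carlotto and Schulz \cite{CS}. When $M$ is a sphere, their ansatz describes the rotation hypersurfaces. It is natural to ask which geometric condition singles these out among so many examples.

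The two-dimensional case suggests an answer. Let $\lambda_1\le\dots\le\lambda_n$ be the principal curvatures and $H=\lambda_1+\dots+\lambda_n$. By Hopf's differential, a closed orientable surface of constant mean curvature is a torus exactly when it has no umbilic point, that is, when $\lambda_2>H/2$ everywhere. The inequality $\lambda_2>H/n$ makes sense in all dimensions, and for $H=0$ it says that one principal curvature is negative and the others are positive. We show that for $n\ge3$ it forces rotational symmetry. Embeddedness is not needed, and apart from one family the weak inequality suffices.

\begin{theorem}\label{main}
Let $\Sigma^n$, $n\ge3$, be a closed, connected, two-sided immersed hypersurface of $\mathbb{S}^{n+1}$ with constant mean curvature $H\ge0$. Suppose that
\begin{equation}\label{hyp}
\lambda_2\ge H/n\qquad\text{at every point.}
\end{equation}
Then one of the following holds:
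\begin{enumerate}[{\rm (i)}]
\item $\Sigma$ is totally umbilic;
\item $\Sigma$ is a rotation hypersurface, and $\lambda_1<\lambda_2=\dots=\lambda_n$ everywhere;
\item $n=3$, $H=0$, and the Gauss--Kronecker curvature vanishes identically.
\end{enumerate}
If $\mathbb{S}^{n+1}$ is replaced by $\mathbb{R}^{n+1}$ or $\mathbb{H}^{n+1}$, then {\rm(i)} holds, so that $\Sigma$ is a round sphere.
\end{theorem}

The hypersurfaces in (ii) are governed by an integrable ordinary differential equation, and are described in \cite{O1,DD,P}. For $H=0$ they are the Otsuki hypersurfaces, among which we count the Clifford hypersurface $S^1(\sqrt{1/n})\times S^{n-1}(\sqrt{(n-1)/n})$. Case (iii) contains Cartan's minimal isoparametric hypersurface, and has been studied in \cite{R,DKSV}.

\begin{corollary}\label{lawson}
Let $\Sigma$ be a closed embedded minimal hypersurface of $\mathbb{S}^{n+1}$.
\begin{enumerate}[{\rm (i)}]
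\item If $n\ge2$ and $\lambda_2>0$ everywhere, then $\Sigma$ is the Clifford hypersurface $S^1\times S^{n-1}$.
\item If $n\ge4$ and $\lambda_2\ge0$ everywhere, then $\Sigma$ is an equator or the Clifford hypersurface $S^1\times S^{n-1}$.
\end{enumerate}
\end{corollary}

For $n=2$, part (i) is Brendle's theorem, which we do not reprove. For $n=3$ the hypothesis concerns the sign of a single function.

\begin{corollary}\label{gk}
Let $\Sigma$ be a closed, connected, two-sided immersed minimal hypersurface of $\mathbb{S}^4$ whose Gauss--Kronecker curvature does not vanish identically. Then either this curvature takes both signs, or $\Sigma$ is an Otsuki hypersurface.
\end{corollary}

\begin{remark}
Rotational symmetry is classical when the equalities $\lambda_2=\dots=\lambda_n$ are assumed; see Otsuki \cite{O1} and do Carmo and Dajczer \cite{DD}. The extensions of Brendle's method to higher dimensions in \cite{AHL,MS} also assume two distinct principal curvatures. Theorem~\ref{main} derives these equalities from an inequality. Corollary~\ref{gk} was known when the Gauss--Kronecker curvature is a nonzero constant, by de Almeida and Brito \cite{AB}.
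\end{remark}

\begin{remark}
The hypotheses cannot be dropped. For $n=2$, condition \eqref{hyp} always holds, and even the strict inequality holds on Lawson's immersed tori \cite{L} and on Wente's tori \cite{W}. Cartan's hypersurface shows that Corollary~\ref{lawson}(ii) fails for $n=3$. For $n\ge4$, the Clifford hypersurface $S^2\times S^{n-2}$ shows that $\lambda_2$ cannot be replaced by $\lambda_3$. Finally, the products $S^1(r)\times S^{n-1}(\sqrt{1-r^2})$ with small $r$ satisfy $\lambda_2>H/n$ with $H<0$, and so do the non-rotational hypersurfaces that bifurcate from them \cite{AP}. We do not determine which hypersurfaces in case {\rm(iii)} are embedded.
\end{remark}

The proof compares the functions $(H/n-\lambda_1)^{\sigma}$ and $(\lambda_2-H/n)^{\sigma}$, where $\sigma=(n-2)/n$. The first is a subsolution of a Schr\"odinger equation. This is a Kato-type refinement of Simons' inequality, with the exponent used by Tam and Zhou \cite{TZ} for the catenoid. The main point is that the second function is a supersolution of the same equation, so that the two must be proportional. The idea that a Hessian with one negative eigenvalue yields a supersolution goes back to Lewy \cite{Le} and to Gleason and Wolff \cite{GW}, who studied the Hessian determinant of harmonic functions. Section~\ref{first} is a constant rank argument in the spirit of \cite{CF}.

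\section{Preliminaries}

We treat the three space forms together. Let $c\in\{1,0,-1\}$ be the ambient curvature, and realize the ambient space in $\mathbb{R}^{n+2}$ as the unit sphere, the hyperplane $\{x_{n+2}=1\}$ or the upper hyperboloid. Let $X$ be the position vector of $\Sigma$, $\nu$ its unit normal and $A$ its shape operator. For tangent fields $V,V'$,
\begin{equation}\label{gw}
\partial_VV'=\nabla_VV'+\langle AV,V'\rangle\nu-c\langle V,V'\rangle X,\qquad \partial_V\nu=-AV .
\end{equation}
A \emph{rotation hypersurface} of $\mathbb{S}^{n+1}$ is one whose image is invariant under the group $SO(n)$ that fixes a two-plane of $\mathbb{R}^{n+2}$ pointwise.

Throughout, $\Sigma$ satisfies the hypotheses of Theorem~\ref{main} and is not totally umbilic. Put
\[
h=H/n\ge0,\qquad \Phi=A-hI,\qquad P=n(c+h^2)-|\Phi|^2 .
\]
By the Codazzi equation, the tensor $\Phi_{ijl}=\nabla_l\Phi_{ij}$ is totally symmetric and trace-free. Simons' identity $\Delta A=HA^2-|A|^2A+ncA-cHI$ \cite{S,NS} becomes
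\begin{equation}\label{simons}
\Delta\Phi=P\Phi+h\,\bigl(n\Phi^2-|\Phi|^2I\bigr).
\end{equation}

Let $\mu_i=\lambda_i-h$ be the eigenvalues of $\Phi$. At a given point, $e_1,\dots,e_n$ denotes a corresponding orthonormal basis of eigenvectors. Hypothesis \eqref{hyp} reads $\mu_2\ge0$. We set
\[
a=-\mu_1=\mu_2+\dots+\mu_n,\qquad b=\mu_2,\qquad d=a-(n-1)b=\sum_{j\ge2}(\mu_j-b).
\]
Then
\begin{equation}\label{basic}
0\le b\le\mu_j\le a\quad(j\ge2),\qquad d\ge0,\qquad a+b=d+nb,\qquad |\Phi|^2\le2a^2 .
\end{equation}
Our aim is to show that $d=0$. The set of non-umbilic points is $\U=\{a>0\}$. On $\U$ the eigenvalue $\mu_1$ is simple, so $a$ and the line spanned by $e_1$ are smooth there. We write $\nabla'$ for the part of the gradient orthogonal to $e_1$.

Since $H$ is constant, $\Sigma$ is real analytic. The number of distinct eigenvalues of $\Phi$ is the rank of the analytic matrix $(\tr\Phi^{i+j})_{0\le i,j<n}$. Hence the open set $\Sigma_0\subset\U$ where this number is maximal has full measure in $\Sigma$. On $\Sigma_0$ the multiplicities are locally constant, and the eigenvalues and eigenspaces are smooth.

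\begin{lemma}\label{pert}
At a point of $\Sigma_0$, let $\mu=\mu_i$ and $\mathcal I=\{j:\mu_j=\mu\}$. Then
\begin{equation}\label{firstvar}
\Phi_{jkl}=\delta_{jk}\nabla_l\mu\qquad\text{for }j,k\in \mathcal I\text{ and all }l .
\end{equation}
If $|\mathcal I|\ge2$, then $\nabla_j\mu=0$ for $j\in \mathcal I$. Moreover
\begin{equation}\label{secondvar}
\Delta\mu=P\mu+h(n\mu^2-|\Phi|^2)+2\sum_{j\notin \mathcal I}\sum_{l}\frac{\Phi_{ijl}^2}{\mu-\mu_j}.
\end{equation}
\end{lemma}

\begin{proof}
Extend $e_i$ to a smooth unit field $V$ with $\Phi V=\mu V$. One differentiation gives
\begin{equation}\label{conn}
\Phi_{ijl}=(\mu-\mu_j)\langle\nabla_lV,e_j\rangle+\delta_{ij}\nabla_l\mu .
\end{equation}
Applied to each index of $\mathcal I$, this is \eqref{firstvar}. If $j\ne k$ lie in $\mathcal I$, then $\nabla_j\mu=\Phi_{kkj}=\Phi_{kjk}=0$. Taking the Laplacian of $\Phi V=\mu V$ and pairing with $V$ gives
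\[
\Delta\mu=(\Delta\Phi)_{ii}+2\sum_{j,l}\Phi_{ijl}\langle\nabla_lV,e_j\rangle .
\]
The terms with $j\in \mathcal I$ vanish, by \eqref{firstvar} and because $|V|=1$. Now use \eqref{conn} and \eqref{simons}.
\end{proof}

We shall also use two known results.

\begin{theorem}[Otsuki \cite{O1,O2}; see also \cite{LiW}]\label{otsuki}
A closed embedded minimal rotation hypersurface of $\mathbb{S}^{n+1}$ is an equator or the Clifford hypersurface $S^1\times S^{n-1}$.
\end{theorem}

\begin{theorem}[Ferus \cite{F}; see also {\cite[Chapter 7]{DT}}]\label{ferus}
Let $\Sigma$ be a complete hypersurface of $\mathbb{S}^{n+1}$. Suppose that $D=\ker A$ is nonzero on the open set where the rank of $A$ is maximal. On this set $D$ is integrable, and its leaves are totally geodesic and complete. For $T\in D$, define the endomorphism $C_T$ of $D^\perp$ by $C_TV=-(\nabla_VT)_{D^\perp}$. Along a unit speed geodesic $\gamma$ in a leaf, $C=C_{\gamma'}$ satisfies $\nabla_{\gamma'}C=C^2+I$.
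\end{theorem}

\section{Rotational symmetry}

Theorem~\ref{main} rests on the following proposition, whose three items are proved in Sections~\ref{first}, \ref{second} and \ref{third}.

\begin{proposition}\label{key}
Under the standing assumptions:
\begin{enumerate}[{\rm (i)}]
\item Either $b>0$ on all of $\U$, or $b=0$ on all of $\Sigma$.
\item If $b>0$ on $\U$, then $d=0$ on $\U$.
\item If $b=0$ on $\Sigma$, then $c=1$, $H=0$ and $n=3$.
\end{enumerate}
\end{proposition}

The passage from $d=0$ to rotational symmetry is classical \cite{O1,DD}. We include it because umbilic points have to be excluded.

\begin{lemma}\label{rot}
If $d=0$ on $\U$, then $\U=\Sigma$, $c=1$, and $\Sigma$ is a rotation hypersurface.
\end{lemma}

\begin{proof}
Here $\Sigma_0=\U$. Let $\Omega$ be a component of $\U$. On $\Omega$ the principal curvature $\lambda=h+b$ has multiplicity $n-1\ge2$, and $\lambda-\lambda_1=nb>0$. Put $\rho=b^{-1/n}$, choose $e_1$ locally, and let a prime denote differentiation along $e_1$.

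By Lemma~\ref{pert}, $\nabla_jb=0$ for $j\ge2$. Hence $\Phi_{1j1}=0$ and $\Phi_{1jl}=\delta_{jl}\,b'$ for $j,l\ge2$, and \eqref{conn} gives
\[
\nabla_{e_1}e_1=0,\qquad \nabla_{e_j}e_1=\frac{\rho'}{\rho}\,e_j\quad(j\ge2).
\]
So $e_1$ is locally the gradient of a function $s$, and $\rho$ is a function of $s$. The plane spanned by $e_1$ and $e_j$ has sectional curvature $-\rho''/\rho$, and the Gauss equation yields $\rho''=-(c+\lambda\lambda_1)\rho$.

Consider the $\mathbb{R}^{n+2}$-valued functions $K=\lambda X+\nu$ and $L=\rho e_1-\rho'X$. By \eqref{gw} they are constant in the directions $e_2,\dots,e_n$, and
\begin{equation}\label{KL}
K'=\frac{nb}{\rho}\,L,\qquad L'=\rho\lambda_1K .
\end{equation}
Therefore the bivector
\[
K\wedge L=\rho\,\nu\wedge e_1+\lambda\rho\,X\wedge e_1-\rho'\,\nu\wedge X
\]
is constant on $\Omega$, up to the sign that comes from the choice of $e_1$. The vectors $X,\nu,e_1$ are linearly independent, uniformly on the compact manifold $\Sigma$, so the coefficient $\rho$ is bounded on $\Omega$. Thus $b$ is bounded below on $\Omega$ by a positive constant. It follows that $\Omega$ is closed, and $\Omega=\Sigma$. Also, $K$ and $L$ span a fixed two-plane $\mathcal P$.

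Suppose $c\le0$. Then the last coordinate $K_{n+2}$ is positive. For $c=0$ it equals $\lambda>0$. For $c=-1$, comparison with the smallest enclosing sphere gives $h>1$, so $\lambda>1$ and $K$ is future-directed and timelike. By \eqref{KL}, the map $K/K_{n+2}$ from $\Sigma$ to the line $\mathcal P\cap\{x_{n+2}=1\}$ has no critical point. This contradicts compactness, so $c=1$.

If $B$ is a skew-symmetric matrix that vanishes on $\mathcal P$, then
\[
\langle BX,\nu\rangle=\langle BX,K\rangle-\lambda\langle BX,X\rangle=0 .
\]
So $BX$ is a tangent field on the closed manifold $\Sigma$, and $X(\Sigma)$ is invariant under $e^{tB}$. These matrices generate the group $SO(n)$ fixing $\mathcal P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and its corollaries]
Suppose that $\Sigma$ is not totally umbilic. If $b>0$ on $\U$, then Proposition~\ref{key}(ii) and Lemma~\ref{rot} give $c=1$ and case (ii) of the theorem. Otherwise Proposition~\ref{key}(i) and (iii) give $c=1$, $n=3$, $H=0$ and $\lambda_2\equiv0$, which is case (iii).

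A closed embedded minimal hypersurface of the sphere is connected and two-sided. So Corollary~\ref{lawson} follows from Theorems~\ref{main} and \ref{otsuki} when $n\ge3$, and from \cite{B} when $n=2$. For Corollary~\ref{gk}, note that $\lambda_1<0<\lambda_3$ wherever $A\ne0$. Thus $\lambda_1\lambda_2\lambda_3\le0$ if and only if $\lambda_2\ge0$. If the Gauss--Kronecker curvature does not take both signs, this can be arranged by the choice of $\nu$.
\end{proof}

\section{Preparations for proposition~\ref{key}}

On $\U$ define
\[
Q=P+h\Bigl(\frac{|\Phi|^2}{a}-na\Bigr),\qquad \sigma=\frac{n-2}{n}\in(0,1).
\]
By \eqref{basic}, $Q$ is bounded.

\begin{lemma}\label{lema}
On $\U$,
\begin{equation}\label{ineqa}
\Delta a\ge Qa+\frac2n\,\frac{|\nabla a|^2}{a}+\sigma\,\frac{|\nabla'a|^2}{a}.
\end{equation}
\end{lemma}

\begin{proof}
By continuity it suffices to work on $\Sigma_0$. Formula \eqref{secondvar} for $\mu_1=-a$ reads
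\[
\Delta a=Qa+2\sum_{j\ge2}\sum_l\frac{\Phi_{1jl}^2}{a+\mu_j}.
\]
Keep only the terms with $l=1$ and $l=j$. Since $\Phi_{1j1}=-\nabla_ja$ and $a+\mu_j\le2a$, those with $l=1$ contribute at least $|\nabla'a|^2/a$. For those with $l=j$, we have
\[
\sum_{j\ge2}\Phi_{1jj}=-\Phi_{111}=\nabla_1a,\qquad \sum_{j\ge2}(a+\mu_j)=na .
\]
By the Cauchy--Schwarz inequality they contribute at least $2(\nabla_1a)^2/(na)$. Since $1=\frac2n+\sigma$, this is \eqref{ineqa}.
\end{proof}

The next lemma is the heart of the proof. It gives the opposite inequality for $b$, with the same potential $Q$ and the same constant $2/n$.

\begin{lemma}\label{lemb}
On $\Sigma_0$,
\begin{equation}\label{ineqb1}
\Delta b\le Qb-h(a+b)d+\frac{6\sqrt n\,|\nabla\Phi|}{a}\,|\nabla b| .
\end{equation}
At the points of $\Sigma_0$ where $b>0$,
\begin{equation}\label{ineqb2}
\Delta b\le(Q-E)\,b+\frac2n\,\frac{|\nabla b|^2}{b},
\qquad\text{where}\quad
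E=\frac db\Bigl(h(a+b)+\frac{2(\nabla_1b)^2}{nb(a+b)}\Bigr)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal I=\{j:\mu_j=b\}$ and $\mathcal J=\{j:\mu_j>b\}$. These sets partition $\{2,\dots,n\}$. By \eqref{secondvar},
\begin{equation}\label{Db}
\Delta b=Pb+h(nb^2-|\Phi|^2)+2\mathcal T,\qquad
\mathcal T=\sum_l\frac{\Phi_{21l}^2}{a+b}-\sum_{j\in \mathcal J}\sum_l\frac{\Phi_{2jl}^2}{\mu_j-b}.
\end{equation}

We begin with the terms of order zero. Since $\mu_j\ge b\ge0$ for $j\ge2$, we have $|\Phi|^2\ge a^2+ab$, that is, $|\Phi|^2-nab\ge ad$. Therefore
\begin{equation}\label{zero}
Pb+h(nb^2-|\Phi|^2)=Qb-h\,\frac{a+b}{a}\bigl(|\Phi|^2-nab\bigr)\le Qb-h(a+b)d .
\end{equation}

Next we examine the positive terms of $\mathcal T$. For $l\in \mathcal I$, \eqref{firstvar} gives $\Phi_{21l}=\delta_{2l}\nabla_1b$. For $l=j\in \mathcal J$, the term $\Phi_{21j}^2/(a+b)$ is at most $\Phi_{2j1}^2/(\mu_j-b)$, because $\mu_j\le a$. It is therefore absorbed by the negative term with $l=1$. Of the remaining negative terms we keep only those with $l=j$. This leaves
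\[
\mathcal T\le\frac{(\nabla_1b)^2}{a+b}+\frac{\Phi_{112}^2}{a+b}-\sum_{j\in \mathcal J}\frac{\Phi_{jj2}^2}{\mu_j-b}.
\]
Put $x=\sum_{j\in \mathcal J}\Phi_{jj2}$ and $y=\nabla_2b$. By Lemma~\ref{pert}, $\sum_{j\in \mathcal I}\Phi_{jj2}=|\mathcal I|\,y$, and $y=0$ if $|\mathcal I|\ge2$. So this sum equals $y$ in every case, and the trace condition gives $\Phi_{112}=-(x+y)$. Since $\sum_{j\in \mathcal J}(\mu_j-b)=d$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{T}
\mathcal T\le\frac{(\nabla_1b)^2}{a+b}+\frac{(x+y)^2}{d+nb}-\frac{x^2}{d}.
\end{equation}
If $\mathcal J$ is empty, then $x=d=0$, and $x^2/d$ is read as zero here and below.

Since $d\le d+nb=a+b$, inequality \eqref{T} implies
\[
\mathcal T\le\frac{(\nabla_1b)^2+y^2+2xy}{a+b}\le\frac{|\nabla b|^2+2|x||\nabla b|}{a}.
\]
As $|\nabla b|\le|\nabla\Phi|$ and $|x|\le\sqrt n\,|\nabla\Phi|$, this proves \eqref{ineqb1}, in view of \eqref{Db} and \eqref{zero}.

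If $b>0$, we use instead the inequality $(x+y)^2/(d+nb)\le x^2/d+y^2/(nb)$. Then \eqref{T} gives
\[
\mathcal T\le\frac{(\nabla_1b)^2}{a+b}+\frac{(\nabla_2b)^2}{nb}
\le\frac{|\nabla b|^2}{nb}-\frac{d\,(\nabla_1b)^2}{nb(a+b)} .
\]
Together with \eqref{Db} and \eqref{zero}, this proves \eqref{ineqb2}.
\end{proof}

The function $b$ need not be smooth outside $\Sigma_0$, but its singularities have the favorable sign.

\begin{lemma}\label{weak}
Let $f=b$ on $\U$, or $f=b^\sigma$ on $\{b>0\}$. Then $f$ is locally Lipschitz. If $g$ is locally bounded and $\Delta f\le g$ at the points of $\Sigma_0$ in the domain of $f$, then $\Delta f\le g$ in the sense of distributions on the whole domain.
\end{lemma}

\begin{proof}
Near a point of $\U$, choose a smooth orthonormal frame of $e_1^\perp$. Then $b$ is the minimum of $\langle\Phi V,V\rangle$ over the unit fields $V$ with constant coefficients in this frame. So in both cases $f$ is locally the minimum of a family of smooth functions that is bounded in $C^2$. Hence $f$ is locally Lipschitz, and locally $\Delta f\le C$ as a distribution. In particular $\Delta f$ is a Radon measure. Its restriction to the open set $\Sigma_0$ is given by the pointwise Laplacian. Its restriction to the complement of $\Sigma_0$ is nonpositive, since that set has volume zero.
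\end{proof}

\section{Proof of first item of proposition~\ref{key}}\label{first}

By \eqref{ineqb1} and Lemma~\ref{weak}, the nonnegative function $b$ is a weak solution of
\[
\Delta b-\langle Y,\nabla b\rangle-Qb\le0\qquad\text{on }\U .
\]
Here $Y=6\sqrt n\,a^{-1}|\nabla\Phi|\,\nabla b/|\nabla b|$ where $\nabla b\ne0$, and $Y=0$ elsewhere. The coefficients $Y$ and $Q$ are measurable and locally bounded on $\U$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, the zero set of $b$ in $\U$ is open.

Suppose that this set is not empty. Then the analytic function $\det\Phi$ vanishes on an open set, and hence on all of $\Sigma$. At a point with $b>0$ we would have $\mu_1<0<\mu_2$, so that $\det\Phi\ne0$. Therefore $b=0$ on $\Sigma$. This proves Proposition~\ref{key}(i).

\section{Proof of second item of proposition~\ref{key}}\label{second}

Assume that $b>0$ on $\U$, and set $u=a^\sigma$ and $w=b^\sigma$. Since $1-\sigma=2/n$, Lemmas~\ref{lema}, \ref{lemb} and \ref{weak} give
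\begin{equation}\label{pair}
\Delta u\ge\sigma Qu+\frac{|\nabla'u|^2}{u},\qquad \Delta w\le\sigma(Q-E)\,w\qquad\text{on }\U,
\end{equation}
the second inequality in the sense of distributions.

\begin{lemma}\label{picone}
The ratio $b/a$ is locally constant on $\U$. Moreover $E=0$ and $\nabla'a=0$ almost everywhere on $\U$.
\end{lemma}

\begin{proof}
For $\varepsilon>0$ let $\phi=\max(u-\varepsilon,0)$. Since $\Sigma$ is closed and $u$ vanishes outside $\U$, this is a Lipschitz function with compact support in $\U$. Testing the first inequality of \eqref{pair} with $\phi$ gives
\[
\int|\nabla\phi|^2+\int\frac{\phi}{u}\,|\nabla'u|^2\le-\sigma\int Qu\phi .
\]
Now test the second inequality with $\phi^2/w$, and use Picone's identity
\[
\bigl\langle\nabla w,\nabla(\phi^2/w)\bigr\rangle=|\nabla\phi|^2-w^2|\nabla(\phi/w)|^2 .
\]
The result is
\[
\int w^2|\nabla(\phi/w)|^2+\sigma\int E\phi^2\le\int|\nabla\phi|^2+\sigma\int Q\phi^2 .
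\]
Adding the two inequalities, we obtain
\[
\int\Bigl(w^2|\nabla(\phi/w)|^2+\sigma E\phi^2+\frac{\phi}{u}\,|\nabla'u|^2\Bigr)
\le\sigma\int Q\phi(\phi-u)=-\sigma\varepsilon\int Q\phi .
\]
The right-hand side tends to zero with $\varepsilon$, because $Q$ and $u$ are bounded. The three terms on the left are nonnegative. By Fatou's lemma,
\[
\int_{\U}\Bigl(w^2|\nabla(u/w)|^2+\sigma Eu^2+|\nabla'u|^2\Bigr)=0 .
\]
Since $u/w$ is locally Lipschitz on $\U$, the lemma follows.
\end{proof}

Let $\Omega$ be a component of $\U$. By Lemma~\ref{picone}, $d/a$ is constant on $\Omega$. Suppose that $d>0$ there. Then $E=0$ forces $h=0$ and $\nabla_1b=0$ almost everywhere on $\Omega$. Since $b/a$ is constant and $\nabla'a=0$, both $a$ and $b$ are positive constants on $\Omega$. In particular $\Omega$ is closed, so $\Omega=\Sigma$.

Now \eqref{ineqa} gives $Q\le0$ and \eqref{ineqb2} gives $Q\ge0$. As $h=0$, this means $P=0$, and \eqref{simons} becomes $\Delta\Phi=0$. Since $\Sigma$ is closed, $\Phi$ is parallel. Then $e_1$ is parallel, and the Gauss equation gives $c-a\mu_j=0$ for every $j\ge2$. Thus $\mu_2=\dots=\mu_n$, which contradicts $d>0$. Hence $d=0$ on every component of $\U$, and Proposition~\ref{key}(ii) is proved.

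\section{Proof of third item of proposition~\ref{key}}\label{third}

Assume that $b=0$ on $\Sigma$. Then $d=a$, and \eqref{ineqb1} reads $0\le-ha^2$ on $\Sigma_0$. So $h=0$. There is no closed minimal hypersurface in $\mathbb{R}^{n+1}$ or $\mathbb{H}^{n+1}$, so $c=1$. It remains to show that $n=3$, which we do by a standard argument with the splitting tensor.

Let $p$ be a point where the rank $r$ of $A$ is maximal. Then $2\le r<n$, and Theorem~\ref{ferus} applies to $D=\ker A$. On $D^\perp$ the operator $A$ is invertible and has exactly one negative eigenvalue.

\begin{lemma}\label{split}
Let $T\in D_p$ be nonzero. Then $AC_T$ is a symmetric trace-free endomorphism of $D_p^\perp$, and $C_T$ has no real eigenvalue.
\end{lemma}

\begin{proof}
Extend $T$ to a local section of $D$. For $V\in D^\perp$, the Codazzi equation gives
\[
(\nabla_TA)V=(\nabla_VA)T=-A\nabla_VT=AC_TV .
\]
The operator $\nabla_TA$ is symmetric and trace-free. Also $\langle(\nabla_TA)T',T'\rangle=-\langle A\nabla_TT',T'\rangle=0$ for every section $T'$ of $D$. This proves the first statement.

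For the second, let $|T|=1$, and let $\gamma:\mathbb{R}\to\Sigma$ be the geodesic in the leaf with $\gamma'(0)=T$. In a parallel frame of $D^\perp$ along $\gamma$, let $Z(s)$ solve $Z'=-CZ$ with $Z(0)=I$. It is invertible for all $s$. From $C'=C^2+I$ we get $Z''=-Z$, so $Z(s)=\cos s\,I-\sin s\,C_T$. Hence $\cot s$ is not an eigenvalue of $C_T$ for any $s\in(0,\pi)$.
\end{proof}

Fix a nonzero $T\in D_p$. By Lemma~\ref{split}, the symmetric operators $AC_T-tA$ on $D^\perp_p$ are invertible for all real $t$, so their signature does not depend on $t$. Letting $t\to\pm\infty$, we see that $A$ and $-A$ have the same signature on $D^\perp_p$. Since $A$ has exactly one negative eigenvalue, $r=2$.

The symmetric trace-free endomorphisms of the plane $D_p^\perp$ form a two-dimensional space, which contains $A$. The linear map $T\mapsto AC_T$ takes $D_p$ into this space. By Lemma~\ref{split}, it sends no nonzero vector to a multiple of $A$. Therefore $\dim D_p=1$, and $n=r+1=3$. This proves Proposition~\ref{key}(iii), and completes the proof of Theorem~\ref{main}.

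\end{document}
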